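# Kingman's coalescent in the noisy F-KPP equation with Allee effect. Genealogies of fully pushed and critical fronts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a population invading the line, whose density solves a reaction-diffusion equation with Wright–Fisher noise of variance $1/N$. Birzu, Hallatschek and Korolev conjectured that the genealogy at a fully pushed front converges to Kingman's coalescent. Results in this direction were known for a branching Brownian motion without competition and for a bistable Moran model. We prove the conjecture for the nonlinear stochastic equation, in the whole fully pushed regime and for a general growth rate.

We also settle the critical point that separates fully pushed from semipushed fronts. There the genealogy is still Kingman's coalescent and the front is still Brownian, but the time scale drops from $N$ to $N/\log N$. In both cases the effective population size is explicit, and the genealogy is asymptotically independent of the position of the front.

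The proof removes the noise with a linear field adapted to the tip, and then builds quadratic approximations of two conserved quantities. At the critical point these must be controlled in a norm for which there is no spectral gap.

## 1 Introduction

### 1.1 The model and assumptions

We consider the equation
$$\partial_tu=\tfrac12\partial_{xx}u+u\,r(u)+\sqrt{\frac{u(1-u)}N}\,\dot W,\qquad x\in\mathbb R,\tag{1}$$
where $\dot W$ is a space-time white noise. The unknown $u\in[0,1]$ is the density relative to the carrying capacity $N$, and $r$ is the growth rate per capita. We write $f(u)=ur(u)$ and $r_0=r(0)$, and assume the following.

- **(A1)** $r\in C^3([0,1])$, $r(1)=0$ and $r'(1)<0$.
- **(A2)** There are $c>0$ with $c^2>2r_0$, and a profile $U$ with $U'<0$ and $U(-\infty)=1$, such that for some $A>0$
$$\tfrac12U''+cU'+f(U)=0,\qquad U(x)\sim Ae^{-\lambda_+x}\quad(x\to+\infty).$$
Here $\beta=\sqrt{c^2-2r_0}$ and $\lambda_\pm=c\pm\beta$.
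- **(A3)** The initial condition $u_0=u_0^N$ is continuous, equals $1$ near $-\infty$ and vanishes on $[c^{-1}\log N,\infty)$. For some $\kappa_0>0$,
$$\sup_x\,(1+e^{cx})|u_0-U|\to0,\qquad \int\big(u_0e^{\lambda_+x}+(1-u_0)e^{-\kappa_0x}\big)dx=O(\sqrt N).$$

Assumption (A2) says that the noiseless equation has a pushed wave. Assumption (A3) holds for $U$ truncated at $\pm c^{-1}\log N$.

**Definition 1.** The front is *fully pushed* if $c<3\beta$, *critical* if $c=3\beta$, and *semipushed* if $c>3\beta$.

When $r_0>0$, the three cases are $\alpha>2$, $\alpha=2$ and $\alpha<2$, where $\alpha=\lambda_+/\lambda_-$ is the exponent of [19]. Fronts with $r_0\le0$, in particular bistable fronts, are fully pushed. We assume throughout that
$$c\le3\beta.\tag{H}$$

**Neutral types.** Following [13, 6], we divide the population into finitely many equally fit types, with densities $v^a\geq0$ and $\sum_av^a=u$. They solve
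$$\partial_tv^a=\tfrac12\partial_{xx}v^a+r(u)v^a+\dot M^a,\qquad d[M^a,M^b]=\tfrac1N\big(\delta_{ab}v^a-v^av^b\big)\,dt\,dx,\tag{2}$$
where the $M^a$ are continuous martingale measures, white in space. Continuous solutions are obtained by the usual approximation and compactness argument [20, 6]. Our results hold for every such solution, and uniqueness is not used.

**The genealogy.** To read off ancestry, we give each individual alive at a given time an independent uniform label in $\{0,1\}^{\mathbb N}$, which its descendants inherit.

Formally, fix $l$ labelling times and a depth $j$. Start with a single type. At each labelling time, split every type into $2^j$ equal parts indexed by $\{0,1\}^j$. Between these times, run (2).

We take the solutions for all depths on one probability space. They are consistent under erasing the last digit of each label, and at each depth their law is invariant under permutations of the possible labels at any one labelling time. Such a family exists: sums of types again solve (2), so it suffices to symmetrise the solution of depth $j$ and extract a weak limit as $j\to\infty$.

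An individual sampled at $(t,x)$ has type $a$ with probability $v^a(t,x)/u(t,x)$. Samples are independent given the solution, and are defined arbitrarily if $u(t,x)=0$. Two sampled individuals *have the same ancestor at the $i$-th labelling time* if their first $i$ labels coincide. For a sample of size $k$, this defines partitions $\pi_1,\dots,\pi_l$ of $\{1,\dots,k\}$.

### 1.2 Main results

Set
$$\varphi=\frac{Ue^{2cx}}{\int U^2e^{2cx}dx},\qquad \psi=\frac{-U'e^{2cx}}{\int (U')^2e^{2cx}dx}.$$
The function $\varphi$ is the reproductive value of an individual, and $\psi$ measures its effect on the position of the front. With $L_N=\frac3{2c}\log N$, define
$$N_e=\frac{N}{\int_{-\infty}^{L_N}\varphi^2U\,dx},\qquad \Sigma^2=\lim_{N\to\infty}\frac{\int_{-\infty}^{L_N}\psi^2U(1-U)\,dx}{\int_{-\infty}^{L_N}\varphi^2U\,dx}.\tag{3}$$
At $+\infty$ we have $\varphi^2U\asymp e^{(c-3\beta)x}$. Hence $N_e\asymp N$ for fully pushed fronts, while for critical fronts
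$$N_e\sim\frac{\lambda_-\big(\int U^2e^{2cx}dx\big)^2}{A^3}\,\frac N{\log N}.$$

**Theorem 1 (Limiting genealogy).** *Assume (A1)–(A3) and (H). Fix $0\le t_1<\dots<t_l<t$ and $x_1,\dots,x_k\in\mathbb R$. Label the population at the times $t_iN_e$. At time $tN_e$, sample $k$ individuals at the positions $ctN_e+x_1,\dots,ctN_e+x_k$. Then, as $N\to\infty$,*
$$(\pi_1,\dots,\pi_l)\ \Longrightarrow\ \big(\Pi(t-t_1),\dots,\Pi(t-t_l)\big),$$
*where $\Pi$ is Kingman's coalescent, in which each pair of blocks merges at rate $1$. The convergence holds jointly with that of the front in Theorem 2, and $\Pi$ is independent of the limit $H$.*

**Theorem 2 (Type frequencies and position of the front).** *Assume (A1)–(A3) and (H), and let $v^a(0)=\theta^a_0u_0$ for a fixed probability vector $\theta_0$. Then*
$$\big(v^a(tN_e,\ ctN_e+x)\big)_a\ \Longrightarrow\ \big(\Theta^a(t)\,U(x-H(t))\big)_a,$$
*locally uniformly in $(t,x)\in[0,\infty)\times\mathbb R$. Here:*

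1. *$\Theta$ is the Wright–Fisher diffusion started from $\theta_0$, that is, the continuous martingale with $d[\Theta^a,\Theta^b]=(\delta_{ab}\Theta^a-\Theta^a\Theta^b)\,dt$.*
2. *$H$ is an independent Brownian motion started from $0$, with variance $\Sigma^2$ and drift $-\nu$. For critical fronts $\nu=\lambda_-\Sigma^2/2$. For fully pushed fronts $\nu$ is given by (17).*

**Example 1.** Let $r(u)=(1-u)(1+Bu)$ with $B>2$. The wave is $U=(1+e^{\sqrt Bx})^{-1}$, with $c=\sqrt B/2+1/\sqrt B$ [12]. Thus $\alpha=B/2$, and (H) means $B\ge4$. Taking $U$ as the variable turns the integrals into Beta integrals, and gives
$$N_e\sim\frac{4\pi N}{\sqrt B\,(B+4)\tan(2\pi/B)}\quad(B>4),\qquad\quad N_e\sim\frac{\pi^2N}{16\log N}\quad(B=4).$$
For $B=4$ we have $\Sigma^2=16/25$ and $\nu=8/25$.

**Remark 1.** In the critical case, cutting the integral in (3) at the point where $U=1/N$ would give the wrong constant, by a factor $2$. Half of the integral comes from the region beyond that point, which is empty most of the time.

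Theorem 2 has two further consequences. First, the invasion leaves a Wright–Fisher path in its wake.

**Corollary 1.** *In the setting of Theorem 2, for $t>0$ and $g\in C_c^\infty((0,\infty))$,*
$$\int v^a(tN_e,yN_e)\,g(y)\,dy\ \Longrightarrow\ \int_0^{ct}\Theta^a(y/c)\,g(y)\,dy .$$

Second, weakly selected mutations follow Kimura's diffusion.

**Corollary 2.** *Let the front be fully pushed and consider two types. Add $s(u)/N_e$ to the growth rate of the first type, where $s(u)=(1-u)s_0(u)$ and $s_0$ is Lipschitz. Then Theorem 2 holds with*
$$d\Theta=\Big(\int s(U)\varphi U\Big)\Theta(1-\Theta)\,dt+\sqrt{\Theta(1-\Theta)}\,dW_1,\qquad dH=\Big(\Theta\int s(U)\psi U-\nu\Big)dt+\Sigma\,dW_2,$$
*where $\Theta$ is the frequency of the first type and $W_1,W_2$ are independent Brownian motions.*

### 1.3 Comparison with previous work

The division of pushed fronts into two classes, and the conjecture on their genealogies, are due to Birzu, Hallatschek and Korolev [1, 2]. The integral $\int\varphi^2U$ was proposed as the coalescence rate by Hallatschek and Nelson [13]. Neutral types in the noiseless equation were studied in [17].

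Much of the rigorous work replaces (1) by a branching Brownian motion with absorption. This was done in [3] for pulled fronts, in [21, 10] for semipushed fronts, and by Schertzer and Tourniaire [19] for fully pushed fronts. The last paper proves a Yaglom law and convergence to the Brownian coalescent point process for $\alpha>2$. In these models the particles do not interact and the position of the front is imposed. We borrow the spine and the choice of cutoff from [21, 19].

For an interacting population, Etheridge and Penington [8] obtained Kingman's coalescent in a spatial Moran model with a bistable cubic reaction term. There the growth rate at the tip is negative, which damps the fluctuations. Effective population sizes are derived from neutral fractions in [9].

The closest result is that of Etheridge, Forien, Hughes and Penington [7]. They prove that the position of a fully pushed solution of (1) converges to a Brownian motion with drift. For $c<3\beta$, the convergence to $H$ in Theorem 2 is therefore theirs, under somewhat different assumptions. They describe the genealogical conjectures as out of reach for (1), and leave the position of the front open at $c=3\beta$. The new results here are the genealogy and the type frequencies for all $c\le3\beta$, their independence from the front, and the position of the front at $c=3\beta$.

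Several tools come from elsewhere. Following a noisy system through the conserved quantities of the noiseless flow is the method of Katzenberger [15] and Funaki [11], also used in [7]. We need only the second order Taylor polynomials of these quantities. Subtracting a linear stochastic convolution is the device of Da Prato and Debussche [4]. The weighted norms go back to Sattinger [18], and the bound on the support adapts the singular test functions of Iscoe [14].

We do not treat semipushed fronts, where multiple mergers are predicted. Nor do we treat the noise $\sqrt{u/N}$ displayed in [19], which does not vanish in the bulk.

### 1.4 Notation

A diffusive rescaling of space and time multiplies $N$ by a constant and lets us assume that
$$c=3/2.$$
Then (H) reads $\lambda_-\le1$ and $\lambda_+\ge2$, with equalities exactly in the critical case.

From now on we work in the frame moving at speed $c$. We write $\mathcal L=\frac12\partial_{xx}+c\partial_x$, $\varepsilon^2=1/N$, $M=\sum_aM^a$ and $\langle g_1,g_2\rangle=\int g_1g_2\,dx$. The standard heat kernel is $p_s$. Note that
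$$(\mathcal L^*+r_0)e^{\lambda x}=P(\lambda)e^{\lambda x},\qquad P(\lambda)=\tfrac12(\lambda-\lambda_-)(\lambda-\lambda_+).$$
By the equation for $U$, the functions $\varphi,\psi$ and their first two derivatives are $O(e^x\wedge e^{3x})$. In the critical case $U=Ae^{-2x}+O(e^{-4x})$ at $+\infty$, and this expansion can be differentiated twice.

We write $a\lesssim b$ if $a\le Cb$ for large $N$, with $C$ independent of $N$. The letter $\kappa$ denotes small positive constants.

## 2 Outline of the proof

### 2.1 Neutral fractions

A *neutral fraction* is a continuous adapted field $0\le v\le u$ such that $v(0)=\theta_0u_0$ for a constant $\theta_0$, and
$$\partial_tv=\mathcal Lv+r(u)v+\dot M^v,\qquad d[M^v]\le\varepsilon^2v\,dt\,dx,\qquad d[M^v,M]=\varepsilon^2v(1-u)\,dt\,dx.$$
Each type in (2) is a neutral fraction, and so is $u$. We fix a finite family of neutral fractions containing $u$. Sums over $v$ run over this family.

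### 2.2 Removing the noise

Let
$$\gamma=1+\frac1{\log N},\qquad\omega=1+e^{\gamma x},\qquad\sigma=-P(\gamma)\gtrsim\frac1{\log N}.$$
Define
$$\eta^v(t,x)=\int_0^t\!\!\int e^{-\sigma(t-s)}p_{t-s}\big(x-y+(c-\gamma)(t-s)\big)\,\omega(y)\,M^v(ds,dy),\qquad\xi^v=\eta^v/\omega .$$
We drop the superscript when $v=u$. A direct computation gives
$$\partial_t\xi^v=(\mathcal L+r_0+\mathcal K)\xi^v+\dot M^v,\qquad\mathcal Kg=-\omega^{-1}\big(\gamma g'+(c\gamma-\gamma^2/2)g\big).\tag{4}$$
Far ahead of the front, $\xi^v$ thus solves the equation linearised at $0$. The difference $b^v=v-\xi^v$ solves an equation with no martingale term:
$$\partial_tb^v=\mathcal Lb^v+r(u)b^v+F^v,\qquad F^v=(r(u)-r_0)\xi^v-\mathcal K\xi^v.\tag{5}$$

We now introduce the position $h(t)$ of the front and the frequency $\theta(t)$ of $v$. Writing $\tilde g(t,x)=g(t,x+h(t))$, we define them by
$$\tilde b=U+w,\quad\langle\psi,w\rangle=0,\qquad\qquad\tilde b^v=\theta\,\tilde b+z,\quad\langle\varphi,z\rangle=0.$$
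Let $\rho_a=e^{ax}+e^{5x/4}$ and $\|g\|_a=\sup\rho_a|g|$. By the implicit function theorem and (5), $h$ and $\theta$ are well defined, adapted and $C^1$ as long as $\|w\|_0$ is small. At time $0$ we have $h\to0$, $\|w\|_0\to0$, $\theta=\theta_0$ and $z=0$.

The deviations from a well-mixed wave are
$$\zeta=\tilde u-U=w+\tilde\xi,\qquad\chi=\tilde v-\theta\tilde u=z+\tilde\xi^v-\theta\tilde\xi .$$
We measure them in two ways. With $\ell_0=\sum_v\|e^{-|x|/4}\eta^v\|_{L^2}$, set
$$\ell=\ell_0+\|w\|_{1/4}+\sum_v\|z\|_{1/4},\qquad\quad Y=\int\Big(|\zeta|+\sum_v|\chi|\Big)e^x\,dx.$$
The quantity $\ell$ sees only a neighbourhood of the front. The quantity $Y$ also sees families that are still far ahead of it.

### 2.3 Choosing the cutoff $L$

An individual at $x$ contributes about $e^x/N$ to $Y$, and individuals reach $x$ at a rate of order $Ne^{-\lambda_+x}$. We need a level that is not reached before time $N_e$, but at which one individual still contributes little. Set
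$$L=\log(Nm),\qquad m=\begin{cases}N^{-\kappa_1}&\text{(fully pushed)},\\(\log N)^{-3/7}&\text{(critical)},\end{cases}$$
where $\kappa_1\in(0,1/4)$ satisfies $\lambda_+(1-\kappa_1)>2$. In both cases $L\asymp\log N$ and
$$N_e\,Ne^{-\lambda_+L}\to0.\tag{6}$$

Fix $T,K>0$, and a small $\delta>0$ to be chosen in Section 5.1. Let $\tau_0$ be the first time at which one of the following holds:
$$t=TN_e,\qquad|h|=K,\qquad\|w\|_0=\delta,\qquad\sup_x|\eta|=m^{1/3},\qquad|\theta|=2\ \text{ for some }v.$$
Let $\tau$ be the minimum of $\tau_0$ and $\inf\{t:\int_L^\infty u\,dx>0\}$.

For fixed $N$, the set $\{0<u<1\}$ is almost surely bounded, locally uniformly in time [16, Theorem 1.1 and Lemma 2.2]. The norms above are therefore finite and continuous in time.

Before $\tau_0$ we have
$$u\lesssim\frac1\omega,\qquad u\lesssim e^{-5x/4}+m^{1/3}e^{-x},\qquad|\chi|\le3\tilde u,\qquad\int(\zeta^2+\chi^2)e^xdx\lesssim\ell^2,\tag{7}$$
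and $1-u\le2\delta$ to the left of a fixed point. Moreover,
$$F^v=g_0+\partial_xg_1\quad\text{with}\quad|g_0|+|g_1|\lesssim|\eta^v|/\omega^2.\tag{8}$$
The forcing thus decays twice as fast as $\xi^v$, which is the reason for the choice of $\xi^v$.

From now on, $o_P(1)$ denotes a process whose supremum over $[0,\tau]$ tends to $0$ in probability.

### 2.4 Three estimates

Let $\varsigma=1$ in the fully pushed case and $\varsigma=L^{-1/2}$ in the critical case.

**Proposition 1 (Stability).**

1. *$\mathbb P(\tau<TN_e,\ |h(\tau)|<K)\to0$.*
2. *For each $X>0$, $\ \ell+\sup_x|\zeta|+\sup_{|x|\le X}|\chi|=o_P(1)$.*
3. *Before $\tau$, $\ |\dot h|+|\dot\theta|\lesssim\ell\lesssim\ell_1+\ell_2$, where $\ell_1=o(1)e^{-\kappa t}$ is deterministic and $\mathbb E\int_0^\tau\ell_2^2\,dt\lesssim\varsigma$.*

**Proposition 2 (Law of large numbers).** *Let $G$ be measurable with $|G|\lesssim e^{2x}$. For $i=1,2$,*
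$$\varepsilon^2\int_0^t\langle G,\tilde u^i\rangle\,ds=\varepsilon^2t\int_{-\infty}^{\log N}GU^i\,dx+o_P(1).$$
*Moreover, $\varepsilon^2\int_0^t\langle G,\chi\rangle\,ds$ and $\varepsilon^2\int_0^t\langle|G|,\tilde u|\chi|\rangle\,ds$ are $o_P(1)$.*

**Proposition 3 (The tip).** *We have $Y=o_P(1)$ and $\int_0^t\ell\,Y^2\,ds=o_P(1)$.*

In Section 6 we add linear and quadratic corrections to $h$ and $\theta$. The corrected processes are martingales, up to an Itô term and a cubic error. Proposition 2 identifies the brackets and the Itô term. Propositions 1 and 3 dispose of the error.

**Challenge 1.** In the critical case, the linearised equation has no spectral gap in the norm $Y$. We must nevertheless bound the quadratic corrections by $Y^2$, with no logarithmic loss. This is done in Section 3.3.

**Challenge 2.** In the critical case, $Y$ is only logarithmically small, while the time interval has length $N/\log N$. In Section 5.3 we use the positivity of $u$ to replace $Y$ by a single linear functional, whose fourth moment can be estimated.

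## 3 Spectral theory

### 3.1 The spectral gap

Let $\mathcal A=\mathcal L+f'(U)$ and $\mathcal B=\mathcal L+r(U)$. We write $(\mathcal S,g_*,g^*)$ for either $(\mathcal A,-U',\psi)$ or $(\mathcal B,U,\varphi)$. Then
$$\mathcal Sg_*=0,\qquad\mathcal S^*g^*=0,\qquad\langle g^*,g_*\rangle=1,\qquad\langle(g^*)',g_*\rangle=c.$$
Let $\mathsf Qg=g-\langle g^*,g\rangle g_*$, and let $K_s(x,y)$ be the kernel of $e^{s\mathcal S}$. The potential of $\mathcal S$ and its derivative are bounded, so Duhamel's formula gives
$$K_s+|(\partial_x+\partial_y)K_s|+\sqrt s\,|\partial_yK_s|\lesssim p_{Cs}(x-y),\qquad s\le1.\tag{9}$$

**Lemma 1.** *Let $a\in\{1/4,1\}$, or let $a=0$ and $\mathcal S=\mathcal A$. For $i\in\{0,1\}$ and $p\in[1,\infty]$,*
$$\|e^{s\mathcal S}\mathsf Q\,\partial_x^ig\|_a\lesssim s^{-\frac i2-\frac1{2p}}e^{-\kappa s}\|\rho_ag\|_{L^p}.$$

*Proof.* The operator $g\mapsto\mathcal S(g_*g)/g_*$ generates the spine, a diffusion with drift $c+g_*'/g_*$ and invariant density $g^*g_*$. The function $V=1/(\rho_ag_*)$ tends to infinity at both ends of the line. The generator applied to $V$, divided by $V$, equals $\rho_a\,\mathcal S(1/\rho_a)$.

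At $+\infty$ this ratio tends to $P(5/4)<0$. At $-\infty$ it tends to $a^2/2-ca+f'(1)<0$ for $\mathcal A$, and to $a^2/2-ca<0$ for $\mathcal B$.

A nondegenerate diffusion with such a Lyapunov function converges to equilibrium exponentially fast in the norm $\sup|\cdot|/V$ [5]. This is the claim for $i=0$ and $p=\infty$. The other cases follow from (9) and the semigroup property. ∎

### 3.2 Heat kernel estimates

**Lemma 2.** *Let $d\in[1/4,1/2]$ and $k(s,y)=\|e^{-|x|/4}p_s(x-y+ds)\|_{L^2(dx)}$. Uniformly in $d$,*
$$\int_0^\infty p_s(y-ds)^2\,\mathrm ds\lesssim|y|^{-1/2}(1\wedge e^y),\tag{10}$$
$$\int_0^\infty k(s,y)\,\mathrm ds\lesssim1,\qquad\int_0^\infty k(s,y)^2\,\mathrm ds\lesssim\begin{cases}(1+y)^{-1/2},&y\ge0,\\e^{y/2},&y<0.\end{cases}\tag{11}$$

*Proof.* The integral in (10) equals $\pi^{-1}e^{2dy}\mathsf K_0(2d|y|)$, where the Bessel function satisfies $\mathsf K_0(x)\lesssim x^{-1/2}e^{-x}$. Convolving (10) with $e^{-|x|/2}$ gives the second bound in (11).

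For the first bound, split the line into unit intervals $I$ and use that $\int_0^\infty\sup_{x\in I}p_s(x-y+ds)\,\mathrm ds\lesssim1$, uniformly in $I$ and $y$. ∎

### 3.3 Two bilinear forms

Differentiating the equations for $\psi$ and $\varphi$, and using $f'(U)-r(U)=Ur'(U)$, we get
$$\mathcal A^*\psi'=-\psi f''(U)U',\qquad\mathcal B^*\varphi'=-\varphi r'(U)U',\qquad\mathcal A^*\varphi=\varphi r'(U)U.\tag{12}$$
Pairing the first and third identities with $U'$ gives
$$\langle\psi f''(U),(U')^2\rangle=\langle\varphi r'(U),UU'\rangle=0.\tag{13}$$
Define
$$\Gamma_1(g_1,g_2)=\int_0^\infty\big\langle\psi f''(U),\,e^{s\mathcal A}g_1\cdot e^{s\mathcal A}g_2\big\rangle ds-c\langle\psi,g_1\rangle\langle\psi,g_2\rangle,$$
$$\Gamma_2(g_1,g_2)=\int_0^\infty\big\langle\varphi r'(U),\,e^{s\mathcal A}g_1\cdot e^{s\mathcal B}g_2\big\rangle ds-c\langle\psi,g_1\rangle\langle\varphi,g_2\rangle .$$
We write $\Gamma_i(y,y')=\Gamma_i(\delta_y,\delta_{y'})$ for their kernels.

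**Lemma 3.** *For $i=1,2$, we have $|\Gamma_i(y,y')|+|(\partial_y+\partial_{y'})\Gamma_i(y,y')|\lesssim e^{y+y'}$.*

*Proof.* Let $|g|_*^2=\int g^2(e^x\wedge e^{3x})\,dx$. We claim that, uniformly in $y$,
$$e^{-y}e^{s\mathcal S}\delta_y=a_s\,g_*+g_s,\qquad|a_s|\lesssim1,\qquad\int_0^\infty\big(|g_s|_*+|g_s|_*^2\big)ds\lesssim1.\tag{14}$$

To see this, let $\xi_s=e^{P(1)s}p_s(x-y+s/2)/(1+e^x)$. This function solves (4) with $\gamma=1$ and no noise. Since $P(1)\le0$, we have $|\xi_s|_*\lesssim k(s,y)$.

The difference $b_s=e^{-y}e^{s\mathcal S}\delta_y-\xi_s$ starts from $b_0=e^{-y}(1+e^y)^{-1}\delta_y$, which has bounded mass against $\rho_1$. It solves $\partial_sb=\mathcal Sb+F_0+\partial_xF_1$. The potential of $\mathcal S$ is $r_0+O(U)$, so, as in (8),
$$\|\rho_1F_0\|_{L^2}+\|\rho_1F_1\|_{L^2}\lesssim k(s,y).$$
By (11), $a_s=\langle g^*,b_s\rangle$ is bounded.

Next, $|\cdot|_*\lesssim\|\cdot\|_1$. We apply Lemma 1, using (9) for the contribution of $b_0$ at times $s\le1$, and obtain
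$$|\mathsf Qb_s|_*\lesssim s^{-1/4}e^{-\kappa s}+\int_0^s(s-s')^{-3/4}e^{-\kappa(s-s')}k(s',y)\,ds'.$$
Young's inequality and (11) give (14) with $g_s=\xi_s+\mathsf Qb_s$.

Insert (14) in the definition of $\Gamma_i$. The product of the two ground states vanishes by (13). The other three products are integrable in $s$ by Cauchy–Schwarz. This bounds $\Gamma_i$.

For the derivative, split the time integral at $s=1$. The part $s\ge1$ is the full integral evaluated at the kernels $K_1(\cdot,y)$ and $K_1(\cdot,y')$. It is controlled by the bound just proved, since $\int|\partial_yK_1|e^xdx\lesssim e^y$. In the part $s\le1$, integrate by parts in $x$. The derivative then falls on the coefficient, or appears as $(\partial_x+\partial_y)K_s$. By (9), the integrand is $O(s^{-1/2}e^{y+y'})$. ∎

By (12), when one argument is a ground state the integrands are exact derivatives in $s$. For instance,
$$\int_0^\infty\langle\varphi r'(U)U',e^{s\mathcal B}g\rangle\,ds=\langle\varphi',g\rangle-c\langle\varphi,g\rangle.$$
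In this way we obtain
$$\Gamma_1(U',g)=\langle\psi',g\rangle,\qquad\Gamma_2(U',g)=\langle\varphi',g\rangle,\qquad\Gamma_2(g,U)=-\langle\varphi,g\rangle.\tag{15}$$
Similarly, by (13) and Lemma 1,
$$2\Gamma_1(\mathcal Ag,g)=-\langle\psi f''(U),g^2\rangle,\qquad\Gamma_2(\mathcal Ag_1,g_2)+\Gamma_2(g_1,\mathcal Bg_2)=-\langle\varphi r'(U),g_1g_2\rangle.\tag{16}$$
In the fully pushed case we set
$$\nu=-\frac{\int\Gamma_1(x,x)\,U(1-U)\,dx}{2\int\varphi^2U\,dx}.\tag{17}$$

## 4 The mass escaping the bulk

### 4.1 First moments

In the critical case let $\lambda=3/2$. In the fully pushed case choose $\lambda$ with $\max(2,\lambda_+-\frac12)<\lambda<\lambda_+$. Decreasing $\kappa_0$ if necessary, set
$$J=\langle u,e^{\lambda x}\rangle+\langle1-u,e^{-\kappa_0x}\rangle,\qquad q(t)=\varepsilon^2\int_0^{t\wedge\tau}\langle u,e^{2x}\rangle\,ds.$$
By (7), $\langle u^2,e^{\lambda_+x}\rangle\lesssim J$ before $\tau_0$.

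**Lemma 4.** *We have $\mathbb E\int_0^{\tau_0}J\,dt\lesssim N_e$ and $\mathbb E\,q(\infty)\lesssim1$. In the critical case, uniformly in $y$,*
$$\mathbb E\int_0^{\tau_0}u(t,y)\,dt\lesssim N_e\,e^{-2y}.\tag{18}$$

*Proof.* The drift of $J$ is
$$\int\big(P(\lambda)+r(u)-r_0\big)ue^{\lambda x}dx+\int\Big(\big(\tfrac12\kappa_0^2+c\kappa_0\big)(1-u)-f(u)\Big)e^{-\kappa_0x}dx.$$
Far to the right, $u$ is small and $P(\lambda)<0$. Far to the left, $f(u)\ge\frac12|f'(1)|(1-u)$. For small $\kappa_0$ the drift is therefore at most $C-\kappa J$. Since $J\ge0$ and $J(0)\lesssim\sqrt N$, the first bound follows.

In the critical case, let $g_y(x)=e^{2x}\wedge e^{x+y}$. Then
$$(\mathcal L^*+r_0)g_y=-\tfrac12e^{2y}\delta_y.\tag{19}$$
The drift of the nonnegative process $\langle u,g_y\rangle$ is thus at most $CJ-\frac12e^{2y}u(t,y)$, which gives (18).

The bound on $q$ follows from the bound on $J$ in the fully pushed case, and from (18) integrated over $[0,L]$ in the critical case. ∎

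### 4.2 The support

**Lemma 5.** *$\mathbb P(\tau<\tau_0)\to0$.*

*Proof.* For $x<L$, let $\vartheta=e^{\lambda_+(x-L)}$ and
$$\Phi=C_1N\frac{\vartheta}{(1-\vartheta)^2}=C_1N\sum_{j\ge1}j\vartheta^j.$$
Set $\Phi=\infty$ on $[L,\infty)$. Since $P(\lambda_+)=0$,
$$(\mathcal L^*+r_0)\Phi=C_1N\sum_{j\ge2}jP(j\lambda_+)\vartheta^j\lesssim C_1N\frac{\vartheta^2}{(1-\vartheta)^4}.$$
For $C_1$ large this is at most $\varepsilon^2\Phi^2/8$. We may also assume that $2\sup|r|\le\varepsilon^2\Phi/8$ on $[L-1,\infty)$.

Let $\Phi_\Lambda=\Phi\wedge\Lambda$ with $\Lambda>\Phi(L-1)$. The drift of $1-e^{-\langle u,\Phi_\Lambda\rangle}$ is
$$e^{-\langle u,\Phi_\Lambda\rangle}\Big\langle u,\ \mathcal L^*\Phi_\Lambda+r(u)\Phi_\Lambda-\tfrac12\varepsilon^2(1-u)\Phi_\Lambda^2\Big\rangle .$$
The kink of $\Phi_\Lambda$ contributes a nonpositive term. On $[L-1,\infty)$ we have $u\le1/2$ before $\tau_0$, so the integrand is nonpositive. On $(-\infty,L-1)$ it is at most $Cu^2\Phi$.

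The drift is therefore at most $CNe^{-\lambda_+L}J$. By optional stopping, (A3) and Lemma 4,
$$\mathbb P\Big(\sup_{t\le\tau_0}\langle u,\Phi_\Lambda\rangle\ge1\Big)\lesssim N_e\,Ne^{-\lambda_+L},$$
uniformly in $\Lambda$. Let $\Lambda\to\infty$ and use (6). ∎

### 4.3 The linear field

In this subsection and in Section 5.3, the noise driving $\eta^v$ is stopped at $\tau$. This changes nothing before $\tau$.

**Lemma 6.** *With probability tending to one, for all $t\le\tau$, all $x$ and all $v$,*
$$|\eta(t,x)|\le\tfrac12m^{1/3},\qquad|\eta^v(t,x)|\le m^{1/3}e^{|x|/8}.$$
*Moreover, $\mathbb E\int_0^\tau\ell_0^2\,dt\lesssim\varsigma$.*

*Proof.* By (7), the bracket of $\omega M^v$ has density $O(me^{y-L})$ on $[0,L]$ and $O(\varepsilon^2)$ on $(-\infty,0)$. It vanishes beyond $L$.

Let $I(t,x)$ be the terminal bracket of the stochastic integral defining $\eta^v(t,x)$. By (10),
$$I(t,x)\lesssim m+\varepsilon^2\sigma^{-1/2}\lesssim m.$$
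For an increment of $\eta^v$ between two space-time points at distance $\varrho\le1$, the usual $L^2$ estimates on the heat kernel bound the bracket by $Cm\varrho^{1/2}$. That bracket is also at most twice the sum of the two values of $I$.

For $v=u$, Lemma 4 gives
$$\mathbb E\iint I\,dt\,dx\lesssim\sigma^{-1/2}\,\varepsilon^2\,\mathbb E\int_0^\tau\langle u(1-u),\omega^2\rangle\,dt\lesssim L.$$
By the Burkholder–Davis–Gundy inequality, the space-time integral of $\mathbb E|\eta|^p$ is $O(Lm^{p/2-1})$. The corresponding integral for increments is $O(L(m\varrho^{1/2})^{p/2-1})$. For large $p$, the fractional Sobolev embedding on unit squares yields
$$\mathbb E\sup|\eta|^p\lesssim Lm^{p/2-1}.$$
Since $Lm^{p/6-1}\to0$ for large $p$, the first bound follows from Markov's inequality.

For general $v$, the noise on $(-\infty,0)$ adds $O(\varepsilon^2\sigma^{-1/2})$ to $I$. Hence $\mathbb E\int_0^{TN_e}\!\int e^{-|x|/8}I\,dx\,dt\lesssim L$, and the same argument gives the second bound.

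Finally, Itô's isometry gives
$$\mathbb E\int_0^\tau\ell_0^2\,dt\lesssim\varepsilon^2\int_{-\infty}^L\omega(y)^2\Big(\mathbb E\int_0^\tau u(t,y)\,dt\Big)\Big(\int_0^\infty k(s,y)^2ds\Big)dy.$$
By (11) and Lemma 4 this is $O(1)$. In the critical case, (18) improves the bound to $O(\varepsilon^2N_e\sqrt L)=O(L^{-1/2})$. ∎

## 5 Proof of the three estimates

### 5.1 Step 1. Stability

*Proof of Proposition 1.* By (5),
$$\partial_tw=\mathcal Aw+\dot h\,(U'+w')+\tilde F+E,$$
$$\partial_tz=\mathcal Bz+(r(\tilde u)-r(U))z+\dot h\,z'-\dot\theta\,(U+w)+\tilde F^v-\theta\tilde F,$$
where
$$E=U\big(r(\tilde u)-r(U)-r'(U)w\big)+\big(r(\tilde u)-r(U)\big)w=O\big(U|\tilde\xi|+\delta|w|\big).$$
The constants in these bounds and in the next two displays do not depend on $\delta$. Pairing the two equations with $\psi$ and $\varphi$, and using (8), we get
$$|\dot h|\lesssim\delta,\qquad|\dot h|\lesssim\ell_0+\delta\|w\|_{1/4},\qquad|\dot\theta|\lesssim\ell_0+\delta\|z\|_{1/4}.$$

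Now apply the projections $\mathsf Q$. They fix $w$ and $z$, and remove $\dot hU'$ and $\dot\theta U$. Let $D=\|w\|_{1/4}+\sum_v\|z\|_{1/4}$. Duhamel's formula and Lemma 1 give
$$D(t)\lesssim e^{-\kappa t}D(0)+\int_0^t(t-s)^{-3/4}e^{-\kappa(t-s)}\big(\delta D(s)+\ell_0(s)\big)ds.$$
Choose $\delta$ small and iterate. We obtain
$$D\lesssim e^{-\kappa t/2}D(0)+j*\ell_0$$
for a fixed integrable function $j\ge0$.

With $\ell_2=\ell_0+j*\ell_0$, part 3 follows from Young's inequality and Lemma 6. Lemma 6 also gives $\ell_0=o_P(1)$, hence $\ell=o_P(1)$.

The same argument for $w$ alone, with $a=0$ and $p=\infty$, gives
$$\sup_{t\le\tau}\|w\|_0\lesssim\|w(0)\|_0+m^{1/3}\to0.$$
Together with Lemma 6, this proves part 2. Evaluating $\theta\tilde u=\tilde v-\chi$ at $x=0$ then shows that $\theta$ lies within $o_P(1)$ of $[0,1]$.

With probability tending to one, $\tau$ is therefore not caused by $w$, $\eta$ or $\theta$. By Lemma 5 it is not caused by the support. This is part 1. ∎

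### 5.2 Step 2. The law of large numbers

For $i=0,1,2$, set
$$R_i=\varepsilon^2\big\langle u,(1+L-x)^ie^{2x}\big\rangle.$$
Before $\tau$ we have $R_0=\dot q\lesssim m$ and $R_1^2\le R_0R_2$. In the critical case, the second bound in (7) gives
$$R_i\lesssim m^{4/3}\asymp L^{-4/7}.\tag{20}$$

Since $h$ and $\theta$ are $C^1$, the change of frame produces no Itô correction. With $dM^\chi=d\tilde M^v-\theta\,d\tilde M$, we have in the weak sense
$$d\tilde u=\big(\mathcal L\tilde u+r(\tilde u)\tilde u+\dot h\,\tilde u'\big)dt+d\tilde M,\qquad d\chi=\big(\mathcal L\chi+r(\tilde u)\chi+\dot h\,\chi'-\dot\theta\,\tilde u\big)dt+dM^\chi.\tag{21}$$
The brackets satisfy
$$d[M^\chi]\lesssim\varepsilon^2\tilde u\,dt\,dx,\qquad d[M^\chi,\tilde M]=\varepsilon^2\chi(1-\tilde u)\,dt\,dx.\tag{22}$$

*Proof of Proposition 2.* Suppose first that the front is fully pushed, so that $\varepsilon^2N_e\asymp1$. On $|x|\le X$ we use Proposition 1(2). Since $\lambda>2$, the region $|x|>X$ contributes at most $Ce^{-\kappa X}\varepsilon^2\int_0^\tau(1+J)\,dt$. We conclude by Lemma 4, letting $X\to\infty$.

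Suppose now that the front is critical. The terms with $\tilde u^2$ and $\tilde u|\chi|$ are at most $C\varepsilon^2\int_0^\tau J\,dt$. They vanish, as does the term with $U^2$, because $\varepsilon^2N_e\to0$.

For the linear terms, write $G=ae^{2x}$ with $a$ bounded, and let
$$g=\int_{-\infty}^{L+K}a(y)\,g_y\,dy.$$
The half-line $x\le L+K$ contains the support of $\tilde u$. On it, by (19),
$$(\mathcal L^*+r_0)g=-\tfrac12G,\qquad|g|+|g'|\lesssim(1+L+K-x)e^{2x},$$
$$g=e^{2x}\Big(\int_0^{L+K}a\,dy+O(1+|x|)\Big).$$
Testing (21) against $g$ gives
$$\tfrac12\varepsilon^2\langle G,\tilde u\rangle\,dt=\varepsilon^2\big\langle(r(\tilde u)-r_0)\tilde u,g\big\rangle dt-\varepsilon^2d\langle\tilde u,g\rangle-\varepsilon^2\dot h\langle\tilde u,g'\rangle\,dt+\varepsilon^2\langle g,d\tilde M\rangle .$$

After integration in time, the last three terms are $o_P(1)$:

- The boundary terms are $O(\sup R_1)$.
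- The term with $\dot h$ is at most $C\int\ell R_1\,dt\lesssim\big(\int\ell^2dt\big)^{1/2}\big(m^{4/3}q(\infty)\big)^{1/2}$.
- The martingale has bracket $O(m^2q(\infty))$.

In the first term we may replace $\tilde u$ by $U$. Indeed, $\varepsilon^2LN_e\asymp1$, so Proposition 1(2) handles $|x|\le X$. By (7), the rest is at most $Ce^{-X/4}\varepsilon^2L\int_0^\tau(1+J)\,dt$.

Testing the equation for $U$ against $g_y$ and letting $y\to\infty$ gives $\langle(r(U)-r_0)U,e^{2x}\rangle=A/2$. Hence
$$\varepsilon^2\int_0^t\langle G,\tilde u\rangle\,ds=\varepsilon^2tA\int_0^{L+K}a\,dy+o_P(1).$$
This is the claim, since $A\int_0^{L+K}a=\int_{-\infty}^{\log N}GU+O(\log\log N)$.

The same computation applies to $\chi$. The source term is now $o_P(1)$, because $\chi\to0$ locally and $|\chi|\le3\tilde u$. The extra term $\varepsilon^2\dot\theta\langle\tilde u,g\rangle$ is $O(\ell R_1)$. ∎

### 5.3 Step 3. The tip

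*Proof of Proposition 3.* Let $n(t)=\langle\xi(t),e^x\rangle$.

**Reduction to $n$.** Since $u\ge0$, the negative part of $\zeta$ is at most $|\zeta|\wedge U$. Since $|\chi|\le3\tilde u$, we also have $|\chi|\le3|\zeta|+3(|\chi|\wedge U)$. For $g=\zeta$ or $g=\chi$, Hölder's inequality and (7) give
$$\int(|g|\wedge U)\,e^xdx\le\Big(\int g^2e^xdx\Big)^{3/10}\Big(\int U^{4/7}e^xdx\Big)^{7/10}\lesssim\ell^{3/5}.$$
Moreover, $\langle\zeta,e^x\rangle=e^{-h}n+O(\ell)$. Therefore
$$Y\lesssim|n|+\ell+\ell^{3/5}.$$
By Proposition 1, $\int_0^t\ell^{2+\kappa}ds=o_P(1)$ for every $\kappa>0$. It thus suffices to prove that
$$n=o_P(1)\qquad\text{and}\qquad\varsigma\int_0^tn^4\,ds=o_P(1).\tag{23}$$
Indeed, the first statement controls $\int\ell_1n^2$, and the second controls $\int\ell_2n^2$ by Cauchy–Schwarz.

**The fourth moment.** The variable $n(t)$ is a stochastic integral against $M(ds,dy)$. Since $e^x/\omega\le1\wedge e^{x/4}$, its kernel is $O(e^{-\sigma(t-s)}e^y)$ for $0\le y\le L$, and $O(e^{-\sigma(t-s)}e^{y/4})$ for $y<0$. Hence
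$$\mathbb E\,n(t)^4\lesssim\mathbb E\,Z(t)^2+\varepsilon^4L^2,\qquad Z(t)=\int_0^te^{-2\sigma(t-s)}dq(s).$$
From $dZ=-2\sigma Z\,dt+dq$ we get
$$\int_0^\infty Z\,dt=\frac{q(\infty)}{2\sigma},\qquad\int_0^\infty Z^2dt=\frac1{2\sigma}\int_0^\infty Z\,dq.$$

In the fully pushed case, $Z\lesssim mL$, so $\mathbb E\int_0^\tau n^4dt\lesssim mL^2\to0$. Also $|n|\lesssim L\sup_x|\eta|\le Lm^{1/3}\to0$ before $\tau$. This proves (23).

In the critical case, $(\mathcal L^*+r_0)\big[(1+L-x)e^{2x}\big]=-\frac12e^{2x}$. With (7), this gives before $\tau$
$$dR_1=-\tfrac12\,dq+O(\varepsilon^2L^2)\,dt+d(\text{martingale}).$$
The process $ZR_1$ is nonnegative and starts from $0$, and $dZ\le dq$. Taking expectations and using (20),
$$\tfrac12\,\mathbb E\int Z\,dq\le\mathbb E\int R_1\,dq+C\varepsilon^2L^2\,\mathbb E\int Z\,dt\lesssim L^{-4/7}.$$
Consequently
$$\mathbb E\int_0^\tau n^4dt\lesssim L^{3/7}.\tag{24}$$
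Since $\varsigma=L^{-1/2}$, this is the second statement in (23).

**The supremum in the critical case.** By (4) and $P(1)=0$,
$$dn=O(\ell_0)\,dt+\langle e^x,dM\rangle,\qquad n(0)=0.$$
Let $S=L^{13/28}$. For $t\ge S$, compare $n(t)$ with the value of smallest modulus on $[t-S,t]$. For $t<S$, compare it with $n(0)$. This gives
$$\sup_{t\le\tau}|n|\le\Big(\frac1S\int_0^\tau n^4dt\Big)^{1/4}+C\Big(S\int_0^\tau\ell_0^2\,dt\Big)^{1/2}+\sup_{\substack{s\le t\le\tau\\t-s\le S}}\Big|\int_s^t\langle e^x,dM\rangle\Big|.$$
By (24) and Lemma 6, both quantities in parentheses have expectation $O(L^{-1/28})$.

The bracket of the martingale is dominated by $q$, and $q(\infty)$ is tight. By Proposition 2, the increments of $q$ over intervals of length $S\ll N_e$ tend to $0$ uniformly. The last term therefore vanishes by the Dubins–Schwarz theorem. ∎

## 6 Convergence of frequencies and genealogies

### 6.1 Two approximate martingales

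Let
$$\mathcal M^\theta(t)=\int_0^t\langle\varphi,dM^\chi\rangle,\qquad\mathcal M^h(t)=\int_0^t\langle\psi,d\tilde M\rangle.$$
Proposition 2, (3) and (22) give
$$[\mathcal M^h](t)=\Sigma^2\,t/N_e+o_P(1),\qquad[\mathcal M^h,\mathcal M^\theta]=o_P(1).\tag{25}$$

**Proposition 4.** *We have*
$$\theta=\theta_0+\mathcal M^\theta+o_P(1),\qquad h=\mathcal M^h-\nu\,t/N_e+o_P(1).$$

*Proof.* Let $\mathcal R=f(\tilde u)-f(U)-f'(U)\zeta$. Then (21) reads
$$d\zeta=\big(\mathcal A\zeta+\mathcal R+\dot h(U'+\zeta')\big)dt+d\tilde M,$$
$$d\chi=\big(\mathcal B\chi+(r(\tilde u)-r(U))\chi+\dot h\chi'-\dot\theta(U+\zeta)\big)dt+dM^\chi.$$

**The frequency.** Set
$$\hat\theta=\theta+\langle\varphi,\chi\rangle+\Gamma_2(\zeta,\chi).$$
By Lemma 3 and Proposition 3, $\hat\theta=\theta+o_P(1)$.

To apply Itô's formula, first restrict the time integral defining $\Gamma_2$ to a compact subinterval of $(0,\infty)$, so that the kernels are $C^2$. For fixed $N$, the functions $\zeta$ and $\chi$ are continuous and bounded by a multiple of $U$. Lemma 1 and (9) then allow us to remove the restriction.

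The drift of $\theta+\langle\varphi,\chi\rangle$ is
$$\big\langle\varphi,(r(\tilde u)-r(U))\chi\big\rangle-\dot h\langle\varphi',\chi\rangle-\dot\theta\langle\varphi,\zeta\rangle.$$
By (15), (16) and (22), the drift of $\Gamma_2(\zeta,\chi)$ is
$$\begin{aligned}&-\langle\varphi r'(U),\zeta\chi\rangle+\dot h\langle\varphi',\chi\rangle+\dot\theta\langle\varphi,\zeta\rangle\\&+\Gamma_2(\mathcal R,\chi)+\Gamma_2\big(\zeta,(r(\tilde u)-r(U))\chi\big)+\dot h\big(\Gamma_2(\zeta',\chi)+\Gamma_2(\zeta,\chi')\big)-\dot\theta\,\Gamma_2(\zeta,\zeta)\\&+\varepsilon^2\int\Gamma_2(x,x)\,\chi\,(1-\tilde u)\,dx.\end{aligned}$$
The first line cancels the previous drift up to $O(\ell^2\sup|\zeta|)$. The second line is $O(\ell^2Y+\ell Y^2)$, by Lemma 3 and (7). The time integrals of these errors are $o_P(1)$ by Propositions 1 and 3. The time integral of the third line is $o_P(1)$ by Proposition 2.

The martingale part of $\Gamma_2(\zeta,\chi)$ has bracket $O(\int Y^2dq)=o_P(1)$. This proves the first claim.

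**The front, fully pushed case.** Set
$$\hat h=h+\langle\psi,\zeta\rangle+\tfrac12\Gamma_1(\zeta,\zeta)=h+o_P(1).$$
We have
$$d\big(h+\langle\psi,\zeta\rangle\big)=\big(\langle\psi,\mathcal R\rangle-\dot h\langle\psi',\zeta\rangle\big)dt+d\mathcal M^h.\tag{26}$$
By (15) and (16), the quadratic correction cancels this drift, with the same errors as above. What remains is the Itô term
$$\tfrac12\varepsilon^2\int\Gamma_1(x,x)\,\tilde u(1-\tilde u)\,dx.$$
By Proposition 2 and (17), its time integral is $-\nu t/N_e+o_P(1)$.

**The front, critical case.** By (26),
$$d\Big(e^h\big(1+\langle\psi,\zeta\rangle\big)\Big)=e^h\big(\langle\psi,\mathcal R\rangle+\dot h\langle\psi-\psi',\zeta\rangle\big)dt+e^hd\mathcal M^h.$$
The expansion of $U$ gives $|\psi-\psi'|\lesssim e^{-|x|}$. The drift is therefore $O(\ell^2)$, and its integral is $o_P(1)$ because $\varsigma\to0$. Thus
$$e^h=1+\int_0^te^h\,d\mathcal M^h+o_P(1).$$
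Since $e^h\ge e^{-K}$, we may apply Itô's formula to the logarithm of $1+\int e^hd\mathcal M^h$. This gives $h=\mathcal M^h-\frac12[\mathcal M^h]+o_P(1)$. By (25) and $\lambda_-=1$, this is the claim. ∎

### 6.2 Proof of Theorems 1 and 2

*Proof of Theorem 2.* Apply the above to the types $v^a$, and write $\theta^a,\chi^a$ for the corresponding quantities. By (2), the bracket of $M^{\chi^a}$ and $M^{\chi^b}$ has density
$$\varepsilon^2\Big((\delta_{ab}\theta^a-\theta^a\theta^b)\,\tilde u+\delta_{ab}\chi^a-\theta^a\chi^b-\theta^b\chi^a-\chi^a\chi^b\Big).\tag{27}$$
This is $O(\varepsilon^2\tilde u)$. By Propositions 2 and 4, the processes $\theta^a(tN_e\wedge\tau)$ are therefore tight in $C([0,T])$.

Tightness lets us approximate the coefficients in (27) uniformly by step functions of time. Proposition 2 with $G=\varphi^2$ then gives
$$[\mathcal M^{\theta^a},\mathcal M^{\theta^b}](t)=\frac1{N_e}\int_0^t(\delta_{ab}\theta^a-\theta^a\theta^b)\,ds+o_P(1).\tag{28}$$

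By Proposition 4 and (25), $\limsup_N\mathbb P(|h(\tau)|=K)$ tends to $0$ as $K\to\infty$. We may thus let $K$ grow with $N$, slowly enough that all the convergences above persist. By Proposition 1(1), $\tau=TN_e$ then holds with probability tending to one.

By Proposition 4, (25) and (28), every limit point of $(\theta,h)(tN_e)$ solves the martingale problem for a Wright–Fisher diffusion and an independent Brownian motion with variance $\Sigma^2$ and drift $-\nu$. This problem is well posed [22].

Finally, $\tilde v^a=\theta^a(U+\zeta)+\chi^a$, and $\zeta$ and $\chi^a$ tend to $0$ locally uniformly by Proposition 1(2). ∎

*Proof of Theorem 1.* Fix a depth $j$. To each word $(a_1,\dots,a_l)$ of labels in $\{0,1\}^j$, associate the field equal to
$$2^{-j(l-i)}\,v^{(a_1,\dots,a_i)}$$
when exactly $i$ labellings have taken place. This field is continuous across the labelling times, and it is a neutral fraction. Proposition 4 applies to it.

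The frequency $\theta$ is linear in $v$, and (27) holds between labelling times. The proof of Theorem 2 therefore shows that the type frequencies converge to a Wright–Fisher diffusion $\Theta$, independent of $H$, in which every type is split evenly at $t_1,\dots,t_l$.

In particular, the sampling probabilities $v^a/u$ at the $k$ positions converge jointly to $\Theta^a(t)$. We now apply the moment duality between the Wright–Fisher diffusion and Kingman's coalescent on each time interval. It describes the limiting labels as follows: run $\Pi$ backwards from time $t$, and give each block of $\Pi(t-t_i)$ an independent uniform $i$-th label in $\{0,1\}^j$.

It remains to let $j\to\infty$, uniformly in $N$. Suppose that the $i$-th labels of two sampled individuals differ at some depth $j'>j$. By invariance under permutations, they form a uniform pair of distinct elements of $\{0,1\}^{j'}$. They therefore agree on the first $j$ digits with probability at most $2^{-j}$.

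Letting $j'\to\infty$, the partitions read at depth $j$ differ from $(\pi_1,\dots,\pi_l)$ with probability at most $lk^22^{-j}$, for every $N$. The same bound holds for the limit. This proves the theorem. ∎

### 6.3 Proof of the corollaries

In both proofs we use Lemma 4 to discard the region at distance more than $X$ from the front. There $\int u(1-u)\,dx\lesssim e^{-\kappa X}J$.

*Proof of Corollary 1.* Return to the original frame, and test (2) against $N_e^{-1}g(x/N_e)$ up to time $tN_e$. The initial term vanishes for large $N$. The diffusion term is $O(1/N_e)$, and the martingale has bracket $O(1/N)$.

The remaining term is
$$\frac1{N_e}\int_0^{tN_e}\!\!\int r(u)\,v^a\,g(x/N_e)\,dx\,ds.$$
Since $|r(u)v^a|\lesssim u(1-u)$, only a bounded neighbourhood of the front matters. By Theorem 2 and $\int f(U)\,dx=c$, this term converges to $c\int_0^t\Theta^a(s)g(cs)\,ds$. ∎

*Proof of Corollary 2.* Let $v$ be the first type in the neutral model, and set
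$$\mathcal G=\frac N{N_e}\iint s_0(u)\big((1-u)\,dM^v+v\,dM\big).$$
The brackets of $\mathcal G$ with $M^v$ and with $M$ both have density $s(u)v/N_e$. Its own bracket has density $O(u(1-u)/N)$.

In both the neutral and the selected model, $\int u(1-u)\,dx$ has locally bounded expectation, by Gronwall's inequality. By Girsanov's theorem, any solution of the selected model therefore has density $\exp(\mathcal G-\frac12[\mathcal G])$ with respect to a neutral solution.

By Proposition 1 and Lemma 4, on the time scale $N_e$ the brackets $[\mathcal G,\mathcal M^\theta]$ and $[\mathcal G,\mathcal M^h]$ converge to the time integrals of
$$\Theta(1-\Theta)\int s(U)\varphi U\,dx\qquad\text{and}\qquad\Theta\int s(U)\psi U\,dx.$$
Likewise, $[\mathcal G]$ converges to the time integral of a bounded function of $\Theta$.

Every limit point of the densities thus has mean one, so the densities are uniformly integrable. Girsanov's theorem applied to the limit gives the stated drifts. ∎
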